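\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Sob}{\mathcal{S}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\theoremstyle{plain}
\numberwithin{equation}{subsection}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[equation]{Example}
\newtheorem{rmk}[equation]{Remark}

\title{Commensurated subgroups of higher rank lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
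We prove the Margulis--Zimmer conjecture for all irreducible lattices in
semisimple Lie groups of real rank at least two, including the cocompact
ones: a commensurated subgroup is finite or has finite index. We deduce
the conjecture for $S$-arithmetic groups over number fields whose
archimedean rank is at least two. The main step is to show that
commensuration indices grow subexponentially. We do this by expressing
their growth rate in terms of integer-valued cocycles over a singular
diagonal flow.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Statement of results}

Margulis \cite{Mar91} proved that a normal subgroup of an irreducible higher
rank lattice is finite or has finite index. He and Zimmer then asked what
happens if normality is required only up to finite index. Two subgroups are
\emph{commensurable} if their intersection has finite index in both, and a
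subgroup $\Lambda \subseteq \Gamma$ is \emph{commensurated} if it is
commensurable with each of its conjugates. The Margulis--Zimmer conjecture
predicts that an infinite commensurated subgroup of a higher rank
$S$-arithmetic group is $S'$-arithmetic for some $S' \subseteq S$; see
\cite[\S 1]{SW13} for its history. For a lattice in a Lie group, this means
that the subgroup has finite index.

Venkataramana \cite{Ven87} proved the conjecture for a family of groups that
includes $\SL_n(\ZZ)$, $n \ge 3$. Shalom and Willis \cite{SW13} treated
Chevalley groups by means of the structure theory of totally disconnected
groups. Recently, Shalom, Venkataramana, and Willis \cite{SVW26} treated
nonuniform arithmetic groups. All of these groups contain unipotent
elements. As far as I know, the conjecture has remained open for every
cocompact lattice in a Lie group.

We will give a proof that applies to cocompact and noncocompact lattices
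alike. Let $G$ be a connected semisimple real Lie group with trivial center,
no compact factors, and real rank at least two. Let $\Gamma \subset G$ be an
irreducible lattice. We do not assume property (T).

\begin{thm}[Theorem \ref{thm:main}] \label{thm:intromain}
Every commensurated subgroup of $\Gamma$ is finite or has finite index.
\end{thm}

In particular, any action of $\Gamma$ on a connected locally finite graph
has finite vertex stabilizers or finite orbits. We also obtain the
conjecture for the $S$-arithmetic groups that contain such a lattice.

\begin{thm}[Theorem \ref{thm:sarith}] \label{thm:intros}
Let $\GG$ be a simply connected, absolutely almost simple group over a number
field $k$ such that $\GG(k \otimes_{\QQ} \RR)$ has real rank at least two.
Let $S$ be a finite set of finite places of $k$. Every infinite
commensurated subgroup of an $S$-arithmetic subgroup of $\GG(k)$ is
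$S'$-arithmetic for some $S' \subseteq S$.
\end{thm}

\begin{rmk}
The conjecture is also stated for groups of archimedean rank zero or one,
and for groups over function fields. We do not treat those cases.
\end{rmk}

Both theorems rest on the following estimate. Let $\ell$ be a word length
on $\Gamma$.

\begin{thm}[Theorem \ref{thm:sub}, Corollary \ref{cor:outer}]
\label{thm:introsub}
Let $\rho$ be a homomorphism from $\Gamma$ to a totally disconnected locally
compact group $H$, and let $U \subseteq H$ be a compact open subgroup. Then
\[ \log\,[U : U \cap \rho(\gamma) U \rho(\gamma)^{-1}] = o(\ell(\gamma))
\quad \text{as } \ell(\gamma) \to \infty \,. \]
If $\Gamma$ has property (T), then $\rho(\Gamma)$ normalizes a compact open
subgroup of $H$.
\end{thm}

\subsection{Summary of the Shalom--Willis argument and outline of the paper}

A commensurated subgroup is the preimage of a compact open subgroup $U$
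under a homomorphism $\rho \colon \Gamma \to H$ as above. By the normal
subgroup theorem, it is enough to find a compact open subgroup normalized by
$\rho(\Gamma)$. For a single element $h \in H$, the obstruction is measured
by Willis' scale \cite{Wil94}, which equals
$\lim_n [U : U \cap h^{-n} U h^{n}]^{1/n}$ \cite{Mol02}. Shalom and Willis
show that the obstruction vanishes for suitable unipotent subgroups, and
then pass to all of $\Gamma$ by bounded generation.

We replace the powers of one element by the sequence of lattice points that
follows a random singular geodesic. The indices along this sequence have an
exponential growth rate, which we call the drift. After recalling some
background in section \ref{sec:prelim}, we show in section \ref{sec:tail}
that the drift is the mean logarithm of a ratio of two indices in a certain
subgroup of $H$. This is an analogue for stationary sequences of the theorem
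of Baumgartner and Willis \cite{BW04} that computes the scale on the closure
of a contraction group. The proof is modeled on the entropy theory of random
walks of Kaimanovich and Vershik \cite{KV83}.

In section \ref{sec:drift}, we use these ratios to build a
$\QQ_{>0}$-valued cocycle for the whole centralizer of the flow. In higher
rank, each of its $p$-adic valuations is cohomologous to a constant along
the flow. This is a simple instance of the kind of cocycle rigidity studied
by Katok and Spatzier \cite{KaSp94}. Since the valuations are integers and
time is continuous, a nonzero constant would produce an eigenfunction of a
mixing flow. So the drift is zero.

Section \ref{sec:length} passes from random geodesics to all elements of
$\Gamma$, using exponential mixing. Section \ref{sec:T} passes from
subexponential growth to boundedness, using property (T) for the closure of
$\rho(\Gamma)$. The plan of first proving subexponential growth and then
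removing it with a form of property (T) is familiar from the work of Brown,
Fisher, and Hurtado \cite{BFH22} on actions on manifolds. Theorems
\ref{thm:intromain} and \ref{thm:intros} are deduced in section
\ref{sec:proof}.

\section{Lattices and indices} \label{sec:prelim}

\subsection{Definitions}

We keep the groups $G$ and $\Gamma$ of the introduction. Irreducibility
means that $\Gamma$ has dense image in $G/G'$ for every nontrivial connected
normal subgroup $G'$. The group $\Gamma$ is finitely generated, and it
projects injectively to each simple factor of $G$.

Fix a Cartan involution and a compatible Iwasawa decomposition $G=KAN$. Let
$\fa$ be the Lie algebra of $A$, and let $(\omega_\alpha)$ be the basis of
$\fa$ dual to the simple roots $\alpha$. The Killing form and the involution
determine a left invariant Riemannian distance $d$ on $G$. We write
$|g|=d(1,g)$. For $k,k' \in K$ and $Y \in \fa$, we have
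$|k e^Y k'| = \|Y\|+O(1)$.

Let $X=\Gamma \backslash G$, with invariant probability measure $m$. For
$x=\Gamma g$, put $\hgt(x)=d(g,\Gamma)$. Choose a Borel map
$G \to \Gamma$, $g \mapsto [g]$, such that $[\gamma g]=\gamma [g]$ for
$\gamma \in \Gamma$ and $d(g,[g])=d(g,\Gamma)$. We identify left
$\Gamma$-invariant functions on $G$ with functions on $X$. The letter $C$
denotes a positive constant that may change from line to line.

\begin{thm}[{\cite[Chapter IV]{Mar91}}] \label{thm:nst}
Every nontrivial normal subgroup of $\Gamma$ has finite index. In
particular, $\Gamma$ has finite abelianization.
\end{thm}

\begin{thm}[{\cite[Theorem A]{LMR00}}] \label{thm:lmr}
We have $C^{-1}|\gamma| \le \ell(\gamma) \le C|\gamma|$ for all
$\gamma \in \Gamma$.
\end{thm}

\subsection{Mixing}

Let $G$ act on $L^2(X)$ by $(\pi(y)f)(x)=f(xy)$, and let $L^2_0(X)$ be the
subspace of functions of mean zero. Each simple factor of $G$ has a
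spectral gap on $L^2_0(X)$; see \cite[Theorem 1.12]{KM99} and
\cite[\S 1]{KeSa09}. By \cite[Theorem 3.4]{KM99}, this gives exponential
mixing in the following form.

\begin{thm} \label{thm:mix}
There are $\kappa,C>0$ and an $L^2$ Sobolev norm $\Sob$ of finite order such
that for all smooth vectors $f_1,f_2 \in L^2(X)$ and all $y \in G$,
\[ \left| \int_X f_1(x) f_2(xy) \,dm - \int_X f_1 \,dm \int_X f_2 \,dm \right|
\le C e^{-\kappa|y|} \Sob(f_1) \Sob(f_2) \,. \]
\end{thm}

\begin{lem} \label{lem:height}
The function $\hgt$ belongs to $L^2(X)$.
\end{lem}
\begin{proof}
Fix a smooth $f_1$ of integral $1$ supported in $\{\hgt<1\}$. For $r>2$, let
$f_2$ be the convolution of the indicator function of $\{\hgt>r\}$ with a
fixed smooth probability density supported in the unit ball of $G$. Then
$\Sob(f_2)$ is bounded independently of $r$, and $f_1(x)f_2(xy)=0$ when
$|y|=r-2$. Hence $m\{\hgt>r\} \le Ce^{-\kappa r}$.
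\end{proof}

\begin{lem} \label{lem:gap}
Let $F \subset G$ be a discrete free subgroup of rank two, and let $\mu$ be
the uniform measure on its generators and their inverses. Then $1-\pi(\mu)$
is invertible on $L^2_0(X)$.
\end{lem}
\begin{proof}
Since $F$ is discrete, $\sum_{y \in F} e^{-n\kappa|y|}<\infty$ for large $n$.
By Theorem \ref{thm:mix}, the representation $L^2_0(X)^{\otimes n}$ of $F$
then has a dense set of vectors with square summable matrix coefficients.
So it is weakly contained in the regular representation
\cite[Theorem 1]{CHH88}. As $F$ is not amenable, it has no almost invariant
vectors, and therefore neither does $L^2_0(X)$. The lemma follows because
$1-\pi(\mu)$ is self-adjoint and
$\langle (1-\pi(\mu))f,f \rangle = \frac12 \sum_y \mu(y)\|\pi(y)f-f\|^2$.
\end{proof}

\subsection{Indices} \label{sec:indices}

For commensurable subgroups $B,B'$ of a group, we write
\[ (B:B') = \frac{[B:B \cap B']}{[B':B \cap B']} \in \QQ_{>0} \,. \]
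The intersection may be replaced by any of its finite index subgroups, so
$(B:B')(B':B'')=(B:B'')$.

Let $H$ be a totally disconnected locally compact group.

\begin{lem} \label{lem:index}
Let $V,V' \subseteq H$ be compact open subgroups. For a subgroup
$W \subseteq H$, put $n(W)=[W \cap V : W \cap V \cap V']$. Then $n(W)$ is
nondecreasing in $W$ and at most $[V:V \cap V']$. If $W$ is the union of an
increasing sequence of subgroups $W_i$, or the intersection of a decreasing
sequence of closed subgroups $W_i$, then $n(W)=n(W_i)$ for large $i$.
\end{lem}
\begin{proof}
The integer $n(W)$ counts the cosets of $V \cap V'$ in $V$ that meet $W$.
There are finitely many cosets, and each is compact.
\end{proof}

Until the end of section \ref{sec:invariant}, we fix a homomorphism
$\rho \colon \Gamma \to H$ and a compact open subgroup $U \subseteq H$. We
write ${}^\gamma W=\rho(\gamma)W\rho(\gamma)^{-1}$, and we put
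\[ U_\gamma = {}^\gamma U \,, \qquad
\nu(\gamma)=\log\,[U:U \cap U_\gamma] \,. \]
By Theorem \ref{thm:nst}, the modular function of $H$ is trivial on
$\rho(\Gamma)$. So conjugation by $\rho(\Gamma)$ preserves Haar measure.

\begin{lem} \label{lem:nu}
We have $\nu(\gamma^{-1})=\nu(\gamma)$,
$\nu(\gamma\delta) \le \nu(\gamma)+\nu(\delta)$, and
$\nu(\gamma) \le C|\gamma|$. For $g,y \in G$,
\[ \nu([g]^{-1}[gy]) \le C\bigl(|y|+\hgt(\Gamma g)\bigr) \,. \]
\end{lem}
\begin{proof}
Symmetry holds because $U$ and $U_\gamma$ have the same measure. Next,
\[ [U:U \cap U_{\gamma\delta}] \le
[U:U \cap U_\gamma \cap U_{\gamma\delta}] \le
[U:U \cap U_\gamma]\,[U_\gamma:U_\gamma \cap U_{\gamma\delta}] \,, \]
which gives subadditivity. Thus $\nu \le C\ell$, and Theorem \ref{thm:lmr}
applies. Finally, $d([g],[gy]) \le 2|y|+2\hgt(\Gamma g)$.
\end{proof}

\section{Tail subgroups} \label{sec:tail}

In this section, we convert the growth rate of $\nu$ along a stationary
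sequence, which is defined by a subadditive limit, into the mean of an
additive quantity.

\subsection{Definitions} \label{sec:taildef}

Let $T$ be a measure preserving transformation of a probability space
$\Omega$, and let $\EE$ denote integration over $\Omega$. Suppose we are
given the following data.
\begin{itemize}
\item A measurable map $\gamma_1 \colon \Omega \to \Gamma$ with
$\EE\,\nu(\gamma_1)<\infty$.
\item A measurable map $V$ from $\Omega$ to a finite set of open subgroups
of $U$.
\end{itemize}
For $n \in \NN=\{0,1,\dotsc\}$, put
\[ \gamma_n(x)=\gamma_1(x)\gamma_1(Tx) \dotsm \gamma_1(T^{n-1}x) \,, \qquad
V_n(x)={}^{\gamma_n(x)}V(T^n x) \,. \]
For $J \subseteq \NN$, put $V_J=\bigcap_{j \in J} V_j$. Intervals in this
section are intervals of integers.

\begin{defn}
The \emph{drift} of these data is
$\sigma=\lim_n \frac1n \EE\,\nu(\gamma_n)$. Their \emph{tail subgroup} is
\[ W(x)=\bigcup_{n \in \NN} V_{[n,\infty)}(x) \,. \]
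\end{defn}

The limit exists by subadditivity. We have
$W(x)={}^{\gamma_1(x)}W(Tx)$. By Lemma \ref{lem:index}, each index used
below is an iterated limit of functions of finitely many $\gamma_n(x)$ and
$V(T^n x)$, so it is measurable.

\begin{ex}
If $V_n=p^{-n}\ZZ_p \times p^n\ZZ_p \subset \QQ_p^2$, then
$[V_0:V_0 \cap V_n]=p^n$. The ratio $(V_n:V_0)=1$ does not detect this
growth. But the tail subgroup is $W=\QQ_p \times 0$, and
$(W \cap V_n:W \cap V_0)=p^n$.
\end{ex}

\subsection{Conditional entropy}

For $I \subset \NN$ finite and $J \subseteq \NN$ nonempty, define
\[ \eta(I \mid J)=\EE \log\,[V_J:V_{I \cup J}] \,. \]
We write $n$ in place of $\{n\}$. This quantity is finite, and it behaves
like a conditional entropy. It is unchanged when $I$ and $J$ are both
shifted by $1$, it is nonincreasing in $J$, and it satisfies the chain rule
\[ \eta(I \cup I' \mid J)=\eta(I \mid J)+\eta(I' \mid I \cup J) \,. \]
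Since $[U:V]$ is bounded,
\begin{equation} \label{eq:twopoint}
\eta(n \mid 0)=\sigma n+o(n) \,, \qquad \eta(0 \mid n)=\sigma n+o(n) \,.
\end{equation}

\begin{lem} \label{lem:num}
We have $\EE \log\,[W \cap V_n:W \cap V_0 \cap V_n]=\sigma n+o(n)$.
\end{lem}
\begin{proof}
As $V_{[n,\infty)} \subseteq W \cap V_n \subseteq V_n$, the left side lies
between $\eta(0 \mid [n,\infty))$ and $\eta(0 \mid n)$. By
\eqref{eq:twopoint}, it is enough to show that these differ by $o(n)$. Put
\[ e_n=\eta([0,n) \mid n)-\eta([0,n) \mid [n,\infty)) \,. \]
Separating $0$ from $[1,n)$ by the chain rule gives
\begin{align*}
e_n = {} & \eta(0 \mid n)-\eta(0 \mid [n,\infty)) \\
& +\eta([1,n) \mid \{0,n\})-\eta([1,n) \mid \{0\} \cup [n,\infty)) \,.
\end{align*}
The second line is nonnegative, so the difference in question is at most
$e_n$. On the other hand, adding the elements of $[0,n)$ one at a time in
decreasing order gives
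\[ e_n=\sum_{j=1}^n
\bigl( \eta(0 \mid [1,j])-\eta(0 \mid [1,\infty)) \bigr) \,. \]
The summands tend to zero by Lemma \ref{lem:index} and dominated
convergence. So $e_n=o(n)$.
\end{proof}

\begin{lem} \label{lem:den}
We have $\EE \log\,[W \cap V_0:W \cap V_0 \cap V_n]=o(n)$.
\end{lem}
\begin{proof}
Fix $n$. By Lemma \ref{lem:index}, the left side is the increasing limit of
$\eta(n \mid \{0\} \cup [j,\infty))$ as $j \to \infty$. For $j>n$, we expand
$\eta(\{n,j\} \mid 0)$ in two ways to obtain
\begin{align*}
\eta(n \mid \{0\} \cup [j,\infty)) & \le \eta(n \mid \{0,j\}) \\
& = \eta(n \mid 0)+\eta(j \mid \{0,n\})-\eta(j \mid 0) \\
& \le \eta(n \mid 0)-\bigl(\eta(j \mid 0)-\eta(j-n \mid 0)\bigr) \,.
\end{align*}
Telescoping over the multiples of $n$ and using \eqref{eq:twopoint}, we see
that the last bracket has limit superior at least $\sigma n$ as
$j \to \infty$. Hence the limit is at most $\eta(n \mid 0)-\sigma n=o(n)$.
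\end{proof}

\subsection{A formula for the drift}

\begin{prop} \label{prop:formula}
We have $\sigma=\EE \log\,(W \cap U_{\gamma_1}:W \cap U)$.
\end{prop}
\begin{proof}
Put $f_n=\log\,(W \cap U_{\gamma_n}:W \cap U)$. Then
$|f_1| \le \nu(\gamma_1)$, and $f_n=\sum_{j<n} f_1 \circ T^j$ by the
equivariance of $W$. Moreover, $f_n$ differs from
$\log\,(W \cap V_n:W \cap V_0)$ by a bounded amount. Lemmas \ref{lem:num}
and \ref{lem:den} now give $n\,\EE f_1=\EE f_n=\sigma n+o(n)$.
\end{proof}

\section{Vanishing of the drift} \label{sec:drift}

Fix a simple root $\alpha$. Let $a_t=\exp(t\omega_\alpha)$ for $t \in \RR$,
and let $L$ be the centralizer of $\omega_\alpha$ in $G$. We will show that
\[ \sigma_\alpha=\lim_{n \to \infty} \frac1n
\int_X \nu([g]^{-1}[ga_n]) \,dm \]
is zero.

\subsection{Integer-valued cocycles}

\begin{prop} \label{prop:integer}
Let $u \colon X \times L \to \ZZ$ be measurable in the first variable.
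Suppose that
\[ u(x,ll')=u(x,l)+u(xl,l') \,, \qquad |u(x,l)| \le C(|l|+\hgt(x)) \,. \]
Then $\int_X u(x,a_t) \,dm=0$ for all $t \in \RR$.
\end{prop}
\begin{proof}
By Lemma \ref{lem:height}, each $u(\cdot,l)$ is square integrable. The
function $t \mapsto \int u(x,a_t) \,dm$ is additive and locally bounded, so
it equals $st$ for some $s \in \RR$. Let $b(l) \in L^2_0(X)$ be
$u(\cdot,l)$ minus its mean. Then $b(ll')=b(l)+\pi(l)b(l')$. Since $a_t$ is
central in $L$,
\begin{equation} \label{eq:commute}
(1-\pi(l))\,b(a_t)=(1-\pi(a_t))\,b(l) \,.
\end{equation}

As $G$ has rank at least two, some simple root vanishes on $\omega_\alpha$.
So $L$ contains a closed subgroup locally isomorphic to $\SL_2(\RR)$, and
hence a discrete free group of rank two. Take $\mu$ as in Lemma
\ref{lem:gap}, and define a real-valued function
\[ \psi=(1-\pi(\mu))^{-1} \sum_l \mu(l)\,b(l) \in L^2_0(X) \,. \]
Averaging \eqref{eq:commute} against $\mu$ gives
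$b(a_t)=(1-\pi(a_t))\psi$. That is, for every $t$ and almost every $x$,
\[ u(x,a_t)=st+\psi(x)-\psi(xa_t) \,. \]
The left side is an integer. So $f=e^{2\pi i\psi}$ satisfies
$f(xa_t)=e^{2\pi ist}f(x)$. By Theorem \ref{thm:mix}, the flow $a_t$ is
mixing, so its eigenfunctions are constant. Therefore $e^{2\pi ist}=1$ for
all real $t$, and $s=0$.
\end{proof}

\subsection{The cocycle attached to a ray}

A tail subgroup depends on the exact sequence of lattice points used to
define it. To remove this dependence, we use all lattice points near a ray
and let the allowed distance tend to infinity.

\begin{defn}
Let $g \in G$, and let $R$ be a positive integer. Let $\Gamma_R(g)$ be the
set of $\gamma \in \Gamma$ such that $d(\gamma,ga_n)<R$ for some
$n \in \NN$. We define
\[ W_R(g)=\{ h \in H \mid h \in U_\gamma
\text{ for all but finitely many } \gamma \in \Gamma_R(g) \} \,. \]
\end{defn}

These subgroups decrease as $R$ increases. They satisfy
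$W_R(\gamma g)={}^\gamma W_R(g)$ and $W_R(ga_1)=W_R(g)$. For $l \in L$, we
have $d(gla_n,ga_n)=|l|$, and so
\begin{equation} \label{eq:cofinal}
W_{R'}(g) \subseteq W_R(gl) \quad \text{and} \quad
W_{R'}(gl) \subseteq W_R(g) \qquad \text{if } R' \ge R+|l| \,.
\end{equation}
For $x=\Gamma g$ and $l \in L$, define
\[ c_R(x,l)=\bigl(W_R(g) \cap U_{[gl]}:W_R(g) \cap U_{[g]}\bigr) \,. \]
This does not depend on the choice of $g$, and it is measurable in $x$ for
the same reason as in section \ref{sec:taildef}. By Lemma \ref{lem:index},
it is a ratio of two positive integers, each nonincreasing in $R$ and at
most $\exp \nu([g]^{-1}[gl])$. It is therefore constant for large $R$. We
call its eventual value $c(x,l) \in \QQ_{>0}$. If $v_p$ is the $p$-adic
valuation, then Lemma \ref{lem:nu} gives
\begin{equation} \label{eq:valuations}
\sum_p |v_p(c(x,l))| \log p \le 2\nu([g]^{-1}[gl]) \le C(|l|+\hgt(x)) \,.
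\end{equation}

\begin{lem} \label{lem:cocycle}
We have $c(x,ll')=c(x,l)\,c(xl,l')$ for all $l,l' \in L$.
\end{lem}
\begin{proof}
By \eqref{eq:cofinal} and the monotonicity in Lemma \ref{lem:index}, the
limit defining $c(xl,l')$ does not change when $W_R(gl)$ is replaced by
$W_R(g)$. All three terms are then computed inside the same subgroup
$W_R(g)$, and the identity is the multiplicativity of $(B:B')$.
\end{proof}

\begin{lem} \label{lem:mean}
We have $\int_X \log c(x,a_1) \,dm=\sigma_\alpha$.
\end{lem}
\begin{proof}
By dominated convergence, it suffices to prove this with $c_R$ in place of
$c$. Let $\Omega=\{\hgt<R\} \subseteq X$, with the normalized restriction of
$m$. The map $x \mapsto xa_1$ is ergodic. Let $r_n(x)$ be its $n$th return
time to $\Omega$, and let $T$ be the first return map. (If $\Gamma$ is
cocompact and $R$ is large, then $\Omega=X$ and $r_n=n$.) Represent each
$x \in \Omega$ by the element $g \in G$ with $[g]=1$, and put
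\[ \gamma_1(x)=[ga_{r_1(x)}] \,, \qquad
V(x)=\bigcap_{d(\gamma,g)<R} U_\gamma \,. \]
The intersection includes $\gamma=1$ and involves only elements with
$|\gamma|<2R$. Recall Kac's formula: for $f \in L^1(X)$,
\[ \int_X f \,dm=\int_\Omega \sum_{0 \le j<r_1(x)} f(xa_j) \,dm \,. \]
Together with Lemmas \ref{lem:height} and \ref{lem:nu}, it shows that
$\nu(\gamma_1)$ is integrable. So we have data as in section
\ref{sec:taildef}, with $\gamma_n(x)=[ga_{r_n(x)}]$.

When $xa_j \notin \Omega$, there is no $\gamma$ with $d(\gamma,ga_j)<R$.
Hence the tail subgroup of these data is $W_R(g)$. Almost everywhere,
$\nu([ga_j])/j \to \sigma_\alpha$ by Kingman's theorem, and
$r_n/n \to 1/m(\Omega)$ by Birkhoff's theorem. Applying Kingman's theorem to
$T$ as well, we find that the drift is $\sigma_\alpha/m(\Omega)$.

Since $W_R(ga_j)=W_R(g)$, the sum in Kac's formula for
$f=\log c_R(\cdot,a_1)$ telescopes. Thus
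\[ \int_X \log c_R(x,a_1) \,dm
=m(\Omega)\,\EE \log\,(W_R(g) \cap U_{\gamma_1}:W_R(g) \cap U) \,, \]
and this equals $\sigma_\alpha$ by Proposition \ref{prop:formula}.
\end{proof}

\begin{cor} \label{cor:zero}
We have $\sigma_\alpha=0$.
\end{cor}
\begin{proof}
By Lemma \ref{lem:cocycle} and \eqref{eq:valuations}, Proposition
\ref{prop:integer} applies to $u=v_p \circ c$ for every prime $p$. The bound
\eqref{eq:valuations} also allows us to integrate
$\log c=\sum_p v_p(c)\log p$ term by term. Now use Lemma \ref{lem:mean}.
\end{proof}

\section{Subexponential growth} \label{sec:length}

Corollary \ref{cor:zero} concerns only typical geodesics. To bound
$\nu(\gamma)$ for a given $\gamma$, we will join $1$ to $\gamma$ by a random
path of length $O(|\gamma|)$ whose pieces are typical.

\subsection{Paths avoiding a ball}

The following lemma is the well-known linear divergence of higher rank
symmetric spaces; compare \cite{DMS10}.

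\begin{lem} \label{lem:path}
For large $R$, any $y,y' \in G$ with $|y|,|y'| \in [R,3R]$ can be joined by
a path of length at most $CR$ on which $|\cdot| \ge R/2$.
\end{lem}
\begin{proof}
Let $K_\alpha$ be the centralizer of $\omega_\alpha$ in $K$. Then
$Q_\alpha=K_\alpha AN$ is a maximal parabolic subgroup. Since the rank is at
least two, every simple reflection has a representative in some $Q_\alpha$.
The Bruhat decomposition therefore gives
$G=Q_{\alpha_1} \dotsm Q_{\alpha_r}$ for a fixed sequence of simple roots.
Each $Q_\alpha$ contains $AN$, so $G=K_{\alpha_1} \dotsm K_{\alpha_r}AN$,
and hence $K=K_{\alpha_1} \dotsm K_{\alpha_r}$.

The group $K$ is compact and connected. After moving $y$ and $y'$ a bounded
distance, we may assume that $y=ke^Y$ and $y'=k'e^{Y'}$ with $k,k' \in K$
and $Y,Y' \in \fa$. Write $k'=kk_1 \dotsm k_r$ with $k_i \in K_{\alpha_i}$,
and let $Y_i$ be the positive multiple of $\omega_{\alpha_i}$ of norm $R$.
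As $\dim \fa \ge 2$, we can go from $ke^Y$ to $ke^{Y_1}$ inside $kA$ by a
path of length $O(R)$ whose $\fa$-coordinate has norm at least $3R/4$. We
then go a bounded distance to $ke^{Y_1}k_1=kk_1e^{Y_1}$. Repeating this for
$Y_2,\dotsc,Y_r$ brings us to $k'e^{Y_r}$, and one more path in $k'A$ brings
us to $y'$.
\end{proof}

\subsection{An invariant pseudometric}

Choose $\epsilon_0>0$ such that $\epsilon_0\nu(\gamma) \le |\gamma|$ for all
$\gamma \in \Gamma$. For $g,g' \in G$, let $D(g,g')$ be the smaller of
$d(g,g')$ and
\[ \inf_{\gamma,\gamma' \in \Gamma} \bigl( d(g,\gamma)
+\epsilon_0\nu(\gamma^{-1}\gamma')+d(\gamma',g') \bigr) \,. \]
By Lemma \ref{lem:nu} and the choice of $\epsilon_0$, the function $D$ is a
$\Gamma$-invariant pseudometric with $D \le d$ and
$D(1,\gamma)=\epsilon_0\nu(\gamma)$. For $s \in G$, put
\[ f_s(\Gamma g)=D(g,gs) \,, \qquad \bar D(s)=\int_X f_s \,dm \,. \]

\begin{lem} \label{lem:meansub}
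We have $\bar D(s)=o(|s|)$ as $|s| \to \infty$.
\end{lem}
\begin{proof}
The function $\bar D$ is subadditive and satisfies $\bar D(s) \le |s|$.
Taking $\gamma=[g]$ and $\gamma'=[gs]$ in the definition gives
\[ \bar D(s) \le 2\int_X \hgt \,dm
+\epsilon_0 \int_X \nu([g]^{-1}[gs]) \,dm \,. \]
So $\bar D(\exp(t\omega_\alpha))=o(t)$ for each $\alpha$, by Corollary
\ref{cor:zero}. Any $s$ can be written as
$k\exp(\sum_\alpha t_\alpha\omega_\alpha)k'$ with $k,k' \in K$ and
$0 \le t_\alpha \le C(|s|+1)$, and the lemma follows.
\end{proof}

\subsection{The uniform estimate}

\begin{thm} \label{thm:sub}
We have $\nu(\gamma)=o(\ell(\gamma))$ as $\ell(\gamma) \to \infty$.
\end{thm}
\begin{proof}
Put $t=|\gamma|$. By Theorem \ref{thm:lmr}, we must show that
$D(1,\gamma)=o(t)$. Fix $\epsilon>0$. The constants $C_i$ below do not
depend on $\epsilon$ or $\gamma$.

By Lemma \ref{lem:meansub}, there is $r \ge 1/\epsilon$ such that
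$\bar D(s) \le \epsilon r$ whenever $|s| \le r$. For these $s$, we have
$0 \le f_s \le r$ and $|f_s(xy)-f_s(x)| \le |y|+|s^{-1}ys|$. Convolving with
one smooth probability density of small support, we obtain smooth vectors
$\tilde f_s$ of mean $\bar D(s)$ such that $|\tilde f_s-f_s| \le 1$ and
$\Sob(\tilde f_s)$ is bounded in terms of $r$.

Conjugation by $\gamma^{-1}$ is $e^{Ct}$-Lipschitz. Choose $C_1>0$ so that
$|b| \le e^{-C_1t}$ implies $|\gamma^{-1}b\gamma| \le 1$. Let $b$ be a random
element of the ball $\{|b| \le e^{-C_1t}\}$ whose density is a rescaled
smooth bump function. For large $t$, the law of $\Gamma b$ has a density of
Sobolev norm at most $e^{C_2t}$. Take $C_3 \ge 1$ with $\kappa C_3>C_2$. By
Theorem \ref{thm:mix}, once $t$ is large in terms of $\epsilon$,
\begin{equation} \label{eq:step}
\EE\,D(by,bys) \le \epsilon r+2 \le 3\epsilon r
\qquad \text{if } |y| \ge C_3t \text{ and } |s| \le r \,.
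\end{equation}

Put $R=2C_3t$, and choose $a \in A$ with $|a|=2R$. Let $z$ be uniformly
distributed in the unit ball of $G$ and independent of $b$. We apply the
triangle inequality to the sequence
\[ 1, \quad bz, \quad bza, \quad b\gamma za, \quad b\gamma z, \quad \gamma \,. \]
Write $b'=\gamma^{-1}b\gamma$, so that $b\gamma z=\gamma b'z$. The first and
last steps each contribute at most $2$. For fixed $b$, the laws of
$\Gamma bz$ and $\Gamma b'z$ are bounded by $C_4m$. So the second and fourth
steps each have expectation at most $C_4\bar D(a)=o(t)$.

For the third step, fix $z$. Both $|za|$ and $|\gamma za|$ lie in $[R,3R]$.
Lemma \ref{lem:path} joins $za$ to $\gamma za$ by a path of length at most
$C_5t$ on which $|\cdot| \ge C_3t$. This path does not depend on $b$. Cut it
into at most $C_5t/r+1$ pieces of length at most $r$, and apply
\eqref{eq:step} to each piece. We get
$\EE\,D(bza,b\gamma za) \le 3\epsilon(C_5t+r)$.

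Altogether, $\limsup D(1,\gamma)/|\gamma| \le 3C_5\epsilon$. Since
$\epsilon$ was arbitrary, the theorem follows.
\end{proof}

\section{Property (T)} \label{sec:T}

\subsection{Invariant vectors} \label{sec:invariant}

We will use the following theorem of Schlichting \cite{Sch80} and
Bergman--Lenstra \cite{BL89}.

\begin{thm} \label{thm:bl}
Let a group $\Delta$ act by automorphisms on a group with a subgroup $V$.
If the indices $[V:V \cap \delta(V)]$, $\delta \in \Delta$, are bounded,
then $V$ is commensurable with a $\Delta$-invariant subgroup.
\end{thm}

Normalize the left Haar measure of $H$ so that $U$ has measure $1$. Let
$\tau$ be the action on $L^2(H)$ by conjugation. It is unitary on
$\rho(\Gamma)$, and
\begin{equation} \label{eq:coeff}
\langle \tau(\rho(\gamma))1_U,1_U \rangle=e^{-\nu(\gamma)} \,.
\end{equation}

\begin{lem} \label{lem:invariant}
If $\rho(\Gamma)$ fixes a nonzero vector of $L^2(H)$, then it normalizes a
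compact open subgroup of $H$.
\end{lem}
\begin{proof}
Let $f$ be such a vector. The function
$\phi(h)=\int_H f(h^{-1}y)\overline{f(y)} \,dy$ is continuous, vanishes at
infinity, and is invariant under conjugation by $\rho(\Gamma)$. So
$M=\{|\phi| \ge \phi(1)/2\}$ is an invariant compact neighborhood of $1$.
Choose a compact open subgroup $V \subseteq M$. Every ${}^\gamma V$ lies in
$M$, so $[{}^\gamma V:{}^\gamma V \cap V] \le |MV/V|$. Theorem \ref{thm:bl}
gives an invariant subgroup commensurable with $V$. Its closure is compact
and open.
\end{proof}

Recall the following consequence of property (T)
\cite[Proposition G.4.2]{BHV08}. Let $\theta$ be the normalized Haar measure
on a compact open symmetric generating set containing $1$. If the averaging
operator of $\theta$ has norm $1$ in a unitary representation, then the
representation has a nonzero invariant vector.

\begin{cor} \label{cor:outer}
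If $\Gamma$ has property (T), then $\rho(\Gamma)$ normalizes a compact open
subgroup of $H$.
\end{cor}
\begin{proof}
Let $P$ be the average of $\tau \circ \rho$ over a finite symmetric
generating set containing $1$. By \eqref{eq:coeff} and Theorem
\ref{thm:sub}, $\langle P^n1_U,1_U \rangle \ge e^{-o(n)}$. So $\|P\|=1$, and
Lemma \ref{lem:invariant} applies.
\end{proof}

\subsection{Completions} \label{sec:completion}

Let $\Lambda$ be a commensurated subgroup of a countable group $\Delta$.
The \emph{Schlichting completion} of $(\Delta,\Lambda)$ is the closure $H$
of the image of the natural map $\rho$ from $\Delta$ to the permutation
group of $\Delta/\Lambda$, for the topology of pointwise convergence. It is
second countable, totally disconnected, and locally compact. The stabilizer
$U$ of the base coset is compact and open, $\rho^{-1}(U)=\Lambda$, and
$[U:U \cap {}^\delta U]=[\Lambda:\Lambda \cap \delta\Lambda\delta^{-1}]$.
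See \cite[\S 3]{SW13}.

Now take $\Delta=\Gamma$. Then $H$ is unimodular, since $\rho(\Gamma)$ is
dense. Choose a finite symmetric generating set $\Sigma \ni 1$ of $\Gamma$.
The compact open set $B=U\rho(\Sigma)U$ generates $H$. Let $\theta$ be the
normalized Haar measure on $B$.

The group $\Gamma$ need not have property (T), but we will show that $H$
does if $\Lambda$ is infinite. Arguments of this kind go back to Shalom
\cite{Sha00}; see also \cite{CS14}. We need two results of \cite{Sha00} on
the reduced cohomology $\overline{H}{}^1$, which is the space of continuous
$1$-cocycles modulo the closure of the coboundaries.

\begin{thm}[{\cite[Theorems 6.1 and 4.1]{Sha00}}] \label{thm:shalom}
\leavevmode
\begin{enumerate}
\item A second countable, compactly generated, locally compact group without
property (T) has an irreducible unitary representation with
$\overline{H}{}^1 \ne 0$.
\item If $G$ is not simple, then every irreducible unitary representation of
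$\Gamma$ with $\overline{H}{}^1 \ne 0$ is pulled back from a continuous
unitary representation of a simple factor of $G$.
\end{enumerate}
\end{thm}

For noncocompact $\Gamma$, the integrability hypothesis behind (2) is
verified in \cite[\S 2]{Sha00}.

\begin{prop} \label{prop:T}
If $\Lambda \subseteq \Gamma$ is infinite and commensurated, then the
Schlichting completion $H$ has property (T).
\end{prop}
\begin{proof}
If $G$ is simple, then $\Gamma$ has property (T), and it has dense image in
$H$. So assume that $G$ is not simple, and suppose that $H$ does not have
property (T). Let $(\lambda,\mathcal{V})$ be the irreducible representation
of $H$ given by Theorem \ref{thm:shalom}(1). By density,
$\lambda \circ \rho$ is irreducible. We first check that it also has nonzero
reduced cohomology.

Partition $B$ into the finitely many nonempty sets of the form
$hU \cap Uh'$. Each is open, so it contains an element $\rho(\gamma)$. Give
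this $\gamma$ the weight $\theta(hU \cap Uh')$, and symmetrize. Since
$\theta$ is symmetric, we obtain a finitely supported symmetric probability
measure $\mu$ on $\Gamma$ whose image in $H/U$ equals that of $\theta$.
(Measures of this type are studied in \cite{BHO23}.)

Let $Z$ be the space of cocycles $b \colon H \to \mathcal{V}$ that vanish on
$U$. They satisfy $b(hu)=b(h)$ and $b(uh)=\lambda(u)b(h)$ for $u \in U$. The
norm $(\int \|b\|^2 d\theta)^{1/2}$ makes $Z$ a Hilbert space, and
convergence in this norm is uniform convergence on compact sets. Since $U$
is compact, every cohomology class is represented in $Z$. So some nonzero
$b \in Z$ is orthogonal to the coboundaries of all $U$-fixed vectors.
Omitting $\rho$ from the notation, put
\[ w=\int b \,d\theta=\sum_\gamma \mu(\gamma)\,b(\gamma) \,. \]
The first expression shows that $w$ is fixed by $U$. The symmetry of $\mu$
and the identity $\lambda(\gamma)^{-1}b(\gamma)=-b(\gamma^{-1})$ give, for
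every $v \in \mathcal{V}$,
\[ \sum_\gamma \mu(\gamma)\,\langle b(\gamma),\lambda(\gamma)v-v \rangle
=-2\langle w,v \rangle \,. \]
Taking $v=w$ shows that $w=0$. So the sum vanishes for every $v$. Since
$\sum_\gamma \mu(\gamma)\|b(\gamma)\|^2>0$, the cocycle $b \circ \rho$ is
not a limit of coboundaries.

By Theorem \ref{thm:shalom}(2), $\lambda \circ \rho$ comes from a simple
factor $G_i$ of $G$. As $H$ is totally disconnected, some nonzero
$v \in \mathcal{V}$ is fixed by an open subgroup of $U$, and hence by a
finite index subgroup $\Lambda' \subseteq \Lambda$. The closure of the image
of $\Lambda'$ in $G_i$ is not compact. Otherwise it would be an infinite
compact group, so its Lie algebra would be nonzero and proper. This Lie
algebra depends only on the commensurability class of $\Lambda'$, so it
would be normalized by the dense image of $\Gamma$, contradicting the
simplicity of $G_i$.

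By the Howe--Moore theorem \cite{HM79}, a vector fixed by a noncompact
closed subgroup of $G_i$ is fixed by $G_i$. Therefore $\lambda \circ \rho$
is trivial, and $b \circ \rho$ is a nonzero homomorphism
$\Gamma \to \mathbb{C}$. This contradicts Theorem \ref{thm:nst}.
\end{proof}

\section{Classification of commensurated subgroups} \label{sec:proof}

\subsection{Lattices in Lie groups}

\begin{thm} \label{thm:main}
Every commensurated subgroup of $\Gamma$ is finite or has finite index.
\end{thm}
\begin{proof}
Let $\Lambda$ be an infinite commensurated subgroup, and use the notation of
section \ref{sec:completion}. Choose a finite set $\Sigma' \subset \Gamma$
with $B=U\rho(\Sigma')$. Since $BU=B$, we have
$B^{n+1}=B^n\rho(\Sigma')$, and so $B^n=U\rho(\Sigma')^n$. The vector $1_U$
is fixed by $\tau(U)$. Hence \eqref{eq:coeff} and Theorem \ref{thm:sub}
give
\[ \langle \tau(\theta)^n1_U,1_U \rangle
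\ge \min_{\gamma \in (\Sigma')^n} e^{-\nu(\gamma)}=e^{-o(n)} \,. \]
So $\|\tau(\theta)\|=1$. By Proposition \ref{prop:T}, $\tau$ has a nonzero
invariant vector. By Lemma \ref{lem:invariant}, $\rho(\Gamma)$ normalizes a
compact open subgroup $U'$. Then $\rho^{-1}(U')$ is a normal subgroup of
$\Gamma$ commensurable with $\Lambda$. It is infinite, so it has finite
index by Theorem \ref{thm:nst}.
\end{proof}

\begin{cor}
A homomorphism from $\Gamma$ to a totally disconnected locally compact group
either has relatively compact image, or is injective with discrete image.
\end{cor}
\begin{proof}
Apply Theorem \ref{thm:main} to the preimage of a compact open subgroup, and
note that $\Gamma$ has no nontrivial finite normal subgroup.
\end{proof}

\subsection{$S$-arithmetic groups}

Let $\GG \subset \GL_e$ be a simply connected, absolutely almost simple group
over a number field $k$. For a finite set $S$ of finite places, let
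$\Gamma_S$ be the group of elements of $\GG(k)$ that lie in
$\GL_e(\mathcal{O}_v)$ for all finite $v \notin S$. A subgroup of $\GG(k)$ is
\emph{$S$-arithmetic} if it is commensurable with $\Gamma_S$. Assume that
$\GG(k \otimes_{\QQ} \RR)$ has real rank at least two. Let $\Delta$ be an
$S$-arithmetic subgroup, and let $\Lambda \subseteq \Delta$ be infinite and
commensurated.

\begin{lem} \label{lem:meet}
The group $\Lambda$ contains a finite index subgroup of
$\Gamma_\varnothing$.
\end{lem}
\begin{proof}
Choose an integer $q \ge 3$ divisible by all primes below $S$. Let $\Gamma$
be the intersection of $\Delta$ with the principal congruence subgroup of
level $q$ in $\Gamma_\varnothing$. It is torsionfree and Zariski dense in
$\GG$. It embeds as an irreducible lattice in the product of the noncompact
factors of the adjoint group of $\GG(k \otimes_{\QQ} \RR)$. By Theorem
\ref{thm:main}, it is enough to rule out the case $\Lambda \cap \Gamma=1$.
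Assume that we are in this case.

The identity component of the Zariski closure of $\Lambda$ is nontrivial and
normalized by $\Gamma$, so it is $\GG$. By the Tits alternative, $\Lambda$
contains a free group $F$ of rank two. Since $\GG \times \GG$ is Noetherian,
there is a finite set $E \subset \Gamma$ with the following property: if
$h,\gamma \in \GG(k)$ and $h$ commutes with $\delta\gamma\delta^{-1}$ for all
$\delta \in E$, then the same holds for all $\delta \in \Gamma$. In that
case $h$ commutes with the whole conjugacy class of $\gamma$ in $\GG$, so
$h$ or $\gamma$ is central.

The group $\Gamma$ has exponential growth, and its congruence subgroup of
level $q^n$ has index at most $e^{Cn}$. By the pigeonhole principle, that
subgroup contains an element $\gamma_n \ne 1$ with $\ell(\gamma_n) \le Cn$.
Let $E_n=\{\delta\gamma_n\delta^{-1} \mid \delta \in E\}$. Apply Theorem
\ref{thm:sub} to the map from $\Gamma$ to the Schlichting completion of
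$(\Delta,\Lambda)$. It shows that
\[ F \cap \bigcap_{\gamma \in E_n} \gamma^{-1}\Lambda\gamma \]
has index $e^{o(n)}$ in $F$. By the pigeonhole principle again, this subgroup
contains an element $h \ne 1$ of word length $o(n)$ in $F$.

The denominators of $h$ and $h^{-1}$ divide $q^j$ for some $j=o(n)$, while
each $\gamma \in E_n$ is congruent to $1$ modulo $q^n$. So for large $n$, the
matrices $h\gamma^{\pm1}h^{-1}$ are integral and congruent to $1$ modulo $q$.
It follows that
\[ \gamma h\gamma^{-1}h^{-1} \in \Lambda \cap \Gamma=1
\qquad \text{for all } \gamma \in E_n \,. \]
Hence $h$ or $\gamma_n$ is central. But both have infinite order, and the
center of $\GG$ is finite.
\end{proof}

The remaining step is a known argument; compare \cite{Ven87,SW13}. It uses
two facts about the group $\GG(k_v)$ at a finite place where it is
noncompact: every proper normal subgroup is central \cite[\S 7.2]{PR94}, and
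every proper open subgroup is compact \cite{Pra82}.

\begin{thm} \label{thm:sarith}
The group $\Lambda$ is $S'$-arithmetic for some $S' \subseteq S$.
\end{thm}
\begin{proof}
Let $S'$ be the set of $v \in S$ such that $\Lambda$ is unbounded in
$\GG(k_v)$. Then $\Lambda'=\Lambda \cap \Gamma_{S'}$ has finite index in
$\Lambda$. Let $M$ be the closure of $\Lambda'$ in
$\prod_{v \in S'} \GG(k_v)$. By strong approximation
\cite[Theorem 7.12]{PR94}, the closure of $\Gamma_\varnothing$ in this
product is open. So $M$ is open by Lemma \ref{lem:meet}.

The projection of $M$ to each factor $\GG(k_v)$ is open and unbounded, so it
is the whole factor. Then $M \cap \GG(k_v)$ is an open normal subgroup of
$\GG(k_v)$, so it is the whole factor too. Thus $\Lambda'$ is dense in the
product, and consequently $\Gamma_{S'}=\Lambda'\Gamma_\varnothing$. By Lemma
\ref{lem:meet}, $\Lambda'$ has finite index in $\Gamma_{S'}$.
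\end{proof}

\begin{thebibliography}{KaSp94}

\bibitem[BFH22]{BFH22}
A.~Brown, D.~Fisher, and S.~Hurtado, \emph{Zimmer's conjecture:
subexponential growth, measure rigidity, and strong property (T)}, Ann. of
Math. (2) \textbf{196} (2022), 891--940.

\bibitem[BHO23]{BHO23}
M.~Bj\"orklund, Y.~Hartman, and H.~Oppelmayer, \emph{Random walks on dense
subgroups of locally compact groups}, Trans. Amer. Math. Soc. \textbf{376}
(2023).

\bibitem[BHV08]{BHV08}
B.~Bekka, P.~de~la Harpe, and A.~Valette, \emph{Kazhdan's property (T)},
Cambridge University Press, 2008.

\bibitem[BL89]{BL89}
G.~M. Bergman and H.~W. Lenstra, Jr., \emph{Subgroups close to normal
subgroups}, J. Algebra \textbf{127} (1989), 80--97.

\bibitem[BW04]{BW04}
U.~Baumgartner and G.~A. Willis, \emph{Contraction groups and scales of
automorphisms of totally disconnected locally compact groups}, Israel J.
Math. \textbf{142} (2004), 221--248.

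\bibitem[CHH88]{CHH88}
M.~Cowling, U.~Haagerup, and R.~Howe, \emph{Almost $L^2$ matrix
coefficients}, J. Reine Angew. Math. \textbf{387} (1988), 97--110.

\bibitem[CS14]{CS14}
D.~Creutz and Y.~Shalom, \emph{A normal subgroup theorem for commensurators
of lattices}, Groups Geom. Dyn. \textbf{8} (2014), 789--810.

\bibitem[DMS10]{DMS10}
C.~Dru\c{t}u, S.~Mozes, and M.~Sapir, \emph{Divergence in lattices in
semisimple Lie groups and graphs of groups}, Trans. Amer. Math. Soc.
\textbf{362} (2010), 2451--2505.

\bibitem[HM79]{HM79}
R.~E. Howe and C.~C. Moore, \emph{Asymptotic properties of unitary
representations}, J. Funct. Anal. \textbf{32} (1979), 72--96.

\bibitem[KaSp94]{KaSp94}
A.~Katok and R.~J. Spatzier, \emph{First cohomology of Anosov actions of
higher rank abelian groups and applications to rigidity}, Publ. Math.
IH\'ES \textbf{79} (1994), 131--156.

\bibitem[KeSa09]{KeSa09}
D.~Kelmer and P.~Sarnak, \emph{Strong spectral gaps for compact quotients of
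products of $\mathrm{PSL}(2,\RR)$}, J. Eur. Math. Soc. \textbf{11} (2009),
283--313.

\bibitem[KM99]{KM99}
D.~Y. Kleinbock and G.~A. Margulis, \emph{Logarithm laws for flows on
homogeneous spaces}, Invent. Math. \textbf{138} (1999), 451--494.

\bibitem[KV83]{KV83}
V.~A. Kaimanovich and A.~M. Vershik, \emph{Random walks on discrete groups:
boundary and entropy}, Ann. Probab. \textbf{11} (1983), 457--490.

\bibitem[LMR00]{LMR00}
A.~Lubotzky, S.~Mozes, and M.~S. Raghunathan, \emph{The word and Riemannian
metrics on lattices of semisimple groups}, Publ. Math. IH\'ES \textbf{91}
(2000), 5--53.

\bibitem[Mar91]{Mar91}
G.~A. Margulis, \emph{Discrete subgroups of semisimple Lie groups},
Springer, 1991.

\bibitem[M\"ol02]{Mol02}
R.~G. M\"oller, \emph{Structure theory of totally disconnected locally
compact groups via graphs and permutations}, Canad. J. Math. \textbf{54}
(2002), 795--827.

\bibitem[PR94]{PR94}
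V.~Platonov and A.~Rapinchuk, \emph{Algebraic groups and number theory},
Academic Press, 1994.

\bibitem[Pra82]{Pra82}
G.~Prasad, \emph{Elementary proof of a theorem of Bruhat--Tits--Rousseau and
of a theorem of Tits}, Bull. Soc. Math. France \textbf{110} (1982),
197--202.

\bibitem[Sch80]{Sch80}
G.~Schlichting, \emph{Operationen mit periodischen Stabilisatoren}, Arch.
Math. \textbf{34} (1980), 97--99.

\bibitem[Sha00]{Sha00}
Y.~Shalom, \emph{Rigidity of commensurators and irreducible lattices},
Invent. Math. \textbf{141} (2000), 1--54.

\bibitem[SVW26]{SVW26}
Y.~Shalom, T.~N. Venkataramana, and G.~A. Willis, \emph{The Margulis Zimmer
conjecture for nonuniform arithmetic groups}, preprint (2026),
arXiv:2607.17078.

\bibitem[SW13]{SW13}
Y.~Shalom and G.~A. Willis, \emph{Commensurated subgroups of arithmetic
groups, totally disconnected groups and adelic rigidity}, Geom. Funct. Anal.
\textbf{23} (2013), 1631--1683.

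\bibitem[Ven87]{Ven87}
T.~N. Venkataramana, \emph{On Zariski dense subgroups of arithmetic groups},
J. Algebra \textbf{108} (1987), 325--339.

\bibitem[Wil94]{Wil94}
G.~A. Willis, \emph{The structure of totally disconnected, locally compact
groups}, Math. Ann. \textbf{300} (1994), 341--363.

\end{thebibliography}
\end{document}
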